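\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assump}{Assumption}
\newcommand{\trip}{|\kern-.1em|\kern-.1em|}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ran}{\operatorname{Range}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Adiabatic Theorem on Arbitrary Interaction Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a gapped system of $n$ spins with few-body interactions of
bounded strength follows its ground state in a time of order
$\sqrt n\,\log^2n$, whatever the geometry of the interactions. The exponent
$1/2$ is optimal, even if one watches a single spin on a tree. We also give a
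uniformly gapped path, on a graph of bounded degree, that leads from a product
state to the toric code. Thus neither the volume-independent adiabatic theorem
nor automorphic equivalence extends to all graphs of bounded degree.
\end{abstract}

\section{Introduction}

This paper determines how slowly a gapped many-body system must be driven when
nothing is assumed about the geometry of its interactions. Our main result,
Theorem \ref{thm:main}, gives a run time that suffices on every interaction
graph. It covers expanders, long-range forces and all-to-all couplings. Two
constructions, Theorems \ref{thm:tree} and \ref{thm:toric}, then show that the
stronger statements known for Euclidean lattices are false in this generality.

The question of the largest admissible driving rate was taken up by
Lychkovskiy, Gamayun and Cheianov \cite{LGC}. For a gapped system of $n$
particles driven in the bulk, they found that a run time $T$ of order $\sqrt n$
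is \emph{necessary} to stay close to the ground state. The general
\emph{sufficient} conditions are much larger, because they involve the operator
norm of the driving term, which is of order $n$. At fixed gap, the theorem of
Jansen, Ruskai and Seiler \cite{JRS} requires $T\gg n^2$. For Gevrey switching,
that of Elgart and Hagedorn \cite{EH} requires $n$ times a power of $\log n$.
The best general bounds known to us are those of Cunningham \cite{Cu}, which
give $n^{3/2}$ for twice differentiable paths and $n\log n$ for analytic ones.
We prove that $\sqrt n\,\log^2n$ suffices for twice differentiable paths.

On Euclidean lattices there is also a theory in which $n$ does not appear.
Ground states along a gapped path are related by a quasi-local unitary
\cite{HW,BMNS}. This is called automorphic equivalence, and it underlies the
usual notion of a gapped phase. Moreover, local observables follow the ground
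state at a driving rate that is independent of the volume \cite{BDF}. Interest
in quantum LDPC codes has raised the problem of carrying this theory over to
graphs of exponential volume growth. Lavasani, Gullans, Albert and Barkeshli
\cite{LGAB} handle growth $\exp(r^{1-\epsilon})$, and their method stops there.
De Roeck, Khemani, Li, O'Dea and Rakovszky \cite{DKLOR} construct the
quasi-local unitary on expanders, for weak perturbations of stabilizer
Hamiltonians. To our knowledge, it has been open whether a uniform gap is enough
on a general graph of bounded degree. We show that it is not.

The intuition for the two halves of the paper is as follows. In a gapped ground
state, an extensive observable fluctuates only on the scale $\sqrt n$. If this
remains true for every term of the adiabatic expansion, then $\sqrt n$ replaces
the operator norm $n$. In the other direction, a tree can amplify a coherent
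signal on its leaves while averaging out their fluctuations. The root then moves
very fast although the gap stays open.

We state the adiabatic theorem in Section 1.1 and the two constructions in
Section 1.2. All three are proved in Section 2, with the help of three technical
lemmas from the Appendix.

\subsection{The Adiabatic Theorem}

Let $\Lambda$ be a set of $n$ sites, each carrying a finite dimensional Hilbert
space. The state space is their tensor product.

\medskip\noindent{\bf Definition}\quad A self-adjoint operator $A$ is
\emph{$k$-local} if $A=\sum_SA_S$, where $S$ runs over the nonempty subsets of
$\Lambda$ with $|S|\le k$, and $A_S$ is self-adjoint and acts only on $S$. Its
\emph{strength} is
\[
\trip A\trip\ =\ \min\ \max_{x\in\Lambda}\ \sum_{S\ni x}\|A_S\|,
\]
where the minimum is over all such representations. This is a norm, and
$\|A\|\le n\,\trip A\trip$.

\begin{assump}\label{a1}
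The path $H(s)$, $s\in[0,1]$, is twice continuously differentiable, each $H(s)$
is $k$-local, and $\trip H(s)\trip$, $\trip\dot H(s)\trip$ and
$\trip\ddot H(s)\trip$ are at most $1$.
\end{assump}

\begin{assump}\label{a2}
There is $\gamma\in(0,1]$ such that, for every $s$, the lowest eigenvalue of
$H(s)$ is simple and lies at distance at least $\gamma$ from the rest of the
spectrum.
\end{assump}

We write $P(s)$ for the ground state projection. If the path is traversed in
time $T$, the state solves
\begin{equation}\label{schr}
i\,\dot\psi_T(s)\ =\ T\,H(s)\,\psi_T(s),\qquad
\psi_T(0)\in\Ran P(0),\quad\|\psi_T(0)\|=1 .
\end{equation}

\begin{thm}\label{thm:main}
There is a constant $C$, depending only on $k$, with the following property. If
Assumptions \ref{a1} and \ref{a2} hold and
\begin{equation}\label{Tcond}
T\ \ge\ C\,\frac{\sqrt n}{\gamma^{5/2}}\,\log^2\frac{2n}{\gamma},
\end{equation}
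then for all $s\in[0,1]$,
\begin{equation}\label{main}
\dist\{\psi_T(s),\,\Ran P(s)\}\ \le\ \frac{C\,\sqrt n}{\gamma^{5/2}\,T}.
\end{equation}
\end{thm}

\noindent{\bf Remarks}
\begin{enumerate}
\item At fixed $\gamma$, the bound \eqref{main} is optimal. Take $n$ independent
qubits with $H(s)=\frac12\sum_x(Z_x\cos s+X_x\sin s)$, where $X,Y,Z$ are the
Pauli matrices. By Rabi's formula, each is excited with probability
$(1+T^2)^{-1}\sin^2(s\sqrt{1+T^2}/2)$. For $T\ge\pi$, the largest distance from
the ground state is therefore of order $\min\{1,\sqrt n/T\}$, as in \cite{LGC}.
The example also shows that \eqref{Tcond} is optimal up to the logarithms. We do
not know whether they can be removed.
\item No metric on $\Lambda$ is involved, and a site may interact with all the
others. The path need not be frustration free, and its derivatives need not
vanish at the end points.
\item The proof uses Nenciu's expansion \cite{Ne} together with an estimate of
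Combes--Thomas type \cite{CT}, in which $\dot H$ plays the part of the position
operator. Exponential concentration of extensive observables in the ground state
itself is due to Kuwahara, Arad, Amico and Vedral \cite{KAAV}. What we need in
addition is that the reduced resolvent preserves this concentration.
\end{enumerate}

\subsection{Gapped Paths on Graphs of Exponential Growth}

The example in Remark 1 concerns the global state. Each of its spins follows the
ground state at a rate independent of $n$, and by \cite{BDF} this is what
happens for short-range interactions on $\mathbb Z^d$. On a tree, a single spin
can be almost as hard to follow as the whole system.

A \emph{schedule} of duration $T$ is a continuous map $\sigma:[0,T]\to[0,1]$
with $\sigma(0)=0$ and $\sigma(T)=1$. The corresponding state solves
$i\,\partial_t\psi=H(\sigma(t))\psi$ and starts in the ground state of $H(0)$.

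\begin{thm}\label{thm:tree}
For every $\delta>0$ there are $k$ and $\gamma,c>0$ such that the following
holds for arbitrarily large $n$. There is a linear path $H(s)=H_0+sV$ that
satisfies Assumptions \ref{a1} and \ref{a2}, on $n$ qubits placed at the
vertices of a tree with root $o$ and degrees at most $k$. Every term of $H_0$
acts on a vertex and its children, $V$ is a uniform field on the leaves, and the
ground states are product states. For every schedule of duration
$T\le c\,n^{1/2-\delta}$,
\[
\max_{0\le t\le T}\ \big|\,\la\psi(t),X_o\,\psi(t)\ra-\Tr\big(P(\sigma(t))X_o\big)\big|
\ \ge\ \tfrac12 .
\]
\end{thm}

The two end points of this path are still related by a product of one-site
unitaries. The next theorem shows that the end points of a gapped path need not
be related by any quasi-local unitary. Distances are measured in the
\emph{interaction graph}, in which two sites are adjacent if some term of the
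Hamiltonian acts on both.

\begin{thm}\label{thm:toric}
There are absolute constants $k$ and $\gamma>0$ such that, for every large $L$,
there is a linear path $H(s)=H_0+sV$ on $n\le L^{17}$ qubits with the following
properties. It satisfies Assumptions \ref{a1} and \ref{a2}, and its interaction
graph has degrees bounded independently of $L$. Moreover:
\begin{enumerate}
\item The ground state $\psi_0$ of $H(0)$ is within $e^{-L/3}$ of a product
state. The ground state of $H(1)$ is within $e^{-L/3}$ of the toric code state
on an $L\times L$ patch, tensored with a product state.
\item Suppose $U$ is a unitary such that
\begin{equation}\label{local}
\big\|[U^*OU,\,O']\big\|\ \le\ \tfrac1{100}\,\|O\|\,\|O'\|
\end{equation}
whenever $|\supp O|\le2L$ and $\dist\{\supp O,\supp O'\}>L/25$. Then
\[
\dist\{U\psi_0,\,\Ran P(1)\}\ \ge\ \tfrac16 .
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
For the path of Theorem \ref{thm:toric}, no schedule of duration $T\le cL$ ends
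within $1/6$ of the final ground state. This remains true, with a smaller $c>0$,
if one adds any time dependent interaction of bounded range and bounded
strength.
\end{cor}

\begin{proof}
We use the Lieb--Robinson bound \cite{HK,NSY}. If $U$ is generated in time $T$
by $k$-local terms of diameter at most $\rho$ and strength at most $J$, then
\[
\|[U^*OU,O']\|\ \le\ 2\,\|O\|\,\|O'\|\,|\supp O|\ e^{vT-d/\rho},
\]
where $d$ is the distance between the supports and $v$ depends only on $k$ and
$J$. This gives \eqref{local} for $T\le cL$ and large $L$.
\end{proof}

\noindent{\bf Remarks}
\begin{enumerate}
\item On Euclidean lattices, the unitary of \cite{HW,BMNS} satisfies
$\|[U^*OU,O']\|\le\|O\|\|O'\|\,|\supp O|\,f(d)$, where $f$ is independent of the
volume and decays faster than any power. Theorem \ref{thm:toric} rules this out
even for $f(d)=o(1/d)$.
\item The mechanism behind Theorem \ref{thm:tree} has precedents. For the
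classical Ising model on a tree, there are temperatures at which the boundary
influences the root while the relaxation time stays bounded \cite{BKMP}.
Symmetry breaking without Goldstone modes on the Bethe lattice is discussed in
\cite{LPS}, and sensitivity to weak boundary fields in quantum clock models is
found numerically in \cite{WNO}.
\item The toric code \cite{Ki} can be grown adiabatically in a time of order $L$
\cite{HL}. We use trees to compress a procedure of this kind into a path of
length one. That local circuits need large depth to prepare such a state is
known \cite{BHV,Ha,AT}. Lemma \ref{lem:strings} is a version of this fact suited
to \eqref{local}.
\item Corollary \ref{cor} gives the lower bound $c\,n^{1/17}$ when only the final
state matters. We do not determine the best exponent for that problem.
\end{enumerate}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:main}}

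In this section $C$ and $c$ denote positive constants that depend only on $k$.
We put
\[
\lambda=\sqrt n\,\gamma^{-5/2},\qquad\eta=\lambda/T .
\]
We shall construct an operator $\Pi(s)$ that is close to $P(s)$ and nearly
invariant under the evolution. Since $H(s)$ has only two derivatives, we cannot
expand it to high order. We use instead the expansion that belongs to its
tangent line, and treat $\ddot H$ as an error.

Consider functions $F(H,V)$ of two self-adjoint operators, defined when the
lowest eigenvalue of $H$ is simple, and set
\[
(DF)(H,V)\ =\ \frac d{dz}\,F(H+zV,V)\Big|_{z=0}.
\]
The proofs of the next two lemmas follow that of the theorem. The first is
Nenciu's construction \cite{Ne}, applied to a straight line.

\begin{lem}\label{lem:alg}
There are operators $P_j(H,V)$, $j\ge0$, which are smooth in $H$ and homogeneous
polynomials of degree $j$ in $V$, such that $P_0$ is the ground state projection
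of $H$ and
\begin{equation}\label{comm}
[H,P_j]\ =\ i\,DP_{j-1},\qquad j\ge1 .
\end{equation}
\end{lem}

\begin{lem}\label{lem:bound}
Let $H$ and $V$ be $k$-local with strength at most $1$, and let $H$ have a simple
lowest eigenvalue with gap at least $\gamma$. There is $C_1$, depending only on
$k$, such that for all $j\ge1$,
\begin{equation}\label{bounds}
\|P_j\|\ \le\ (C_1j^2\lambda)^j,\qquad
\|DP_{j-1}\|\ \le\ \gamma\,(C_1j^2\lambda)^j .
\end{equation}
\end{lem}

Let $m=\lfloor(4eC_1\eta)^{-1/2}\rfloor$. If the constant in \eqref{Tcond} is
large enough, then $m\ge1$. Define
\[
\Pi(s)\ =\ \sum_{j=0}^{m-1}T^{-j}\,P_j\big(H(s),\dot H(s)\big).
\]
By the chain rule, the derivative of $P_j(H,\dot H)$ is $DP_j+P_j'$, where
\[
P_j'\ =\ \frac d{dt}\,P_j\big(H,\ \dot H\cos t+\ddot H\sin t\big)\Big|_{t=0}.
\]
The function of $t$ in this formula is a trigonometric polynomial of degree at
most $j$. By homogeneity and \eqref{bounds}, its norm is at most
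$2^{j/2}(C_1j^2\lambda)^j$, and the same bound holds for its Fourier
coefficients. Hence $P_0'=0$ and
\[
\|P_j'\|\ \le\ j(j+1)\,2^{j/2}\,(C_1j^2\lambda)^j\ \le\ (4C_1j^2\lambda)^j .
\]
By \eqref{comm}, all the terms $DP_j$ but the last cancel in
\begin{equation}\label{resid}
\dot\Pi+iT\,[H,\Pi]\ =\ T^{1-m}\,DP_{m-1}+\sum_{j=1}^{m-1}T^{-j}P_j' .
\end{equation}

For $j\le m$ we have $4C_1j^2\eta\le1/e$, so
\[
\sum_{j=1}^{m-1}(4C_1j^2\eta)^j\ \le\ 4C_1\eta\sum_{j\ge1}j^2e^{1-j}\ \le\ C\eta .
\]
This bounds the sum in \eqref{resid}, and it also gives
$\|\Pi(s)-P(s)\|\le C\eta$. The first term on the right of \eqref{resid} has norm
at most
\[
\gamma T\,(C_1m^2\eta)^m\ \le\ \sqrt n\,\gamma^{-3/2}\,\eta^{-1}\,e^{-m}.
\]
Since $m\ge c\,\eta^{-1/2}$, we have $e^{-m/2}\le C\eta^2$. If the constant in
\eqref{Tcond} is large enough, we also have $e^{-m/2}\le(\gamma/2n)^{3/2}$. Thus
the norm of \eqref{resid} is at most $C\eta$.

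Let $U(s)$ be the propagator of \eqref{schr}. The derivative of $U^*\Pi U$ is
$U^*(\dot\Pi+iT[H,\Pi])U$. We integrate and replace $\Pi$ by $P$ at both ends to
obtain
\[
\|\,U(s)P(0)U(s)^*-P(s)\,\|\ \le\ C\eta .
\]
Applying this operator to $\psi_T(s)$ gives \eqref{main}.\qed

\medskip
In the two proofs that follow, $E$ is the lowest eigenvalue of $H$, $\psi$ is a
unit ground state, $P$ is the projection onto it, and $P^\perp=1-P$. We write $R$
for the reduced resolvent, which equals $(H-E)^{-1}$ on $\Ran P^\perp$ and
vanishes on $\psi$. We also put $\bar V=V-\Tr(PV)$.

\begin{proof}[\bf Proof of Lemma \ref{lem:alg}]
Set $P_0=P$ and, recursively,
\begin{equation}\label{rec}
\begin{gathered}
Y_j=i\,DP_{j-1},\qquad S_j=\sum_{l=1}^{j-1}P_lP_{j-l},\\
P_j\ =\ RY_jP-PY_jR+S_j-2PS_jP .
\end{gathered}
\end{equation}
Smoothness and homogeneity are clear. Let $\epsilon$ be a formal variable. The
map $\mathcal D=i\epsilon D-[H,\cdot\,]$ is a derivation. We show by induction on
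$j$ that $\Sigma=\sum_{l<j}\epsilon^lP_l$ satisfies
\begin{equation}\label{ind}
\mathcal D\Sigma=\epsilon^jY_j,\qquad
\Sigma^2-\Sigma=\epsilon^jS_j+O(\epsilon^{j+1}).
\end{equation}
This is true for $j=1$. Assume it for some $j$. Since $\Sigma$ commutes with
$\Sigma^2-\Sigma$, we have $[P,S_j]=0$. Applying $\mathcal D$ to the second
identity and comparing the coefficients of $\epsilon^j$ gives
\[
[H,S_j]\ =\ Y_j-Y_jP-PY_j\ =\ P^\perp Y_jP^\perp-PY_jP .
\]
Since $P[H,S_j]P=0$, it follows that $PY_jP=0$. Also $[H,PS_jP]=0$. Therefore
\[
[H,P_j]\ =\ P^\perp Y_jP+PY_jP^\perp+P^\perp Y_jP^\perp\ =\ Y_j ,
\]
which is \eqref{comm}. From \eqref{rec} and $[P,S_j]=0$ we also get
$PP_j+P_jP+S_j=P_j$. These two identities give \eqref{ind} with $j+1$ in place
of $j$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:bound}]
A \emph{word} is a product of the letters $P$, $R$, $\bar V$ that contains at
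least one $P$. A \emph{monomial} is an expression $w_0\Tr(w_1)\cdots\Tr(w_p)$,
where $p\ge0$ and the $w_i$ are words. Its length is its total number of letters.
We first count the monomials in $P_j$ and then estimate each of them.

First order perturbation theory gives
\begin{gather*}
DP=-R\bar VP-P\bar VR,\qquad
DR=-R\bar VR+R^2\bar VP+P\bar VR^2,\\
D\bar V=2\Tr(P\bar VR\bar V).
\end{gather*}
So $D$ maps a monomial of length $l$ to a combination of monomials of length at
most $l+3$, whose coefficients have absolute sum at most $3l$. Each of them has
one more $\bar V$ and one more $R$ than the original.

We have $P_1=i(P\bar VR^2-R^2\bar VP)$. By \eqref{rec} and induction, $P_j$ is a
combination of monomials of length at most $6j-2$, each with $j$ letters $\bar V$
and $2j$ letters $R$. The absolute sum $N_j$ of the coefficients satisfies
$N_1=2$ and
\[
N_j\ \le\ 36\,j\,N_{j-1}+3\sum_{l=1}^{j-1}N_lN_{j-l}.
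\]
Since $\sum_{l=1}^{j-1}l!\,(j-l)!\le j!$, induction gives
$N_j\le\frac16\,72^j\,j!$. It follows that $DP_{j-1}$ is a combination of
monomials of length at most $6j$, each with $j$ letters $\bar V$ and $2j-1$
letters $R$, and with absolute coefficient sum at most $72^j\,j!$.

To estimate a word, let $\theta=\sqrt{\gamma/n}/(28k)$ and $v=\theta\bar V$. For
$\alpha\in[0,1]$ we introduce the norm
\[
\|\phi\|_\alpha^2\ =\ \la\phi,\cosh(2\alpha v)\,\phi\ra
\ =\ \tfrac12\|e^{\alpha v}\phi\|^2+\tfrac12\|e^{-\alpha v}\phi\|^2
\ \ge\ \|\phi\|^2 .
\]
By Lemma \ref{lem:CT}, $\|\psi\|_1\le6$, and both $P$ and $\gamma R$ have norm at
most $12$ with respect to each $\|\cdot\|_\alpha$. For $\alpha<\alpha'$ we have
$x^2\cosh(2\alpha x)\le(\alpha'-\alpha)^{-2}\cosh(2\alpha'x)$, so
\[
\|v\phi\|_\alpha\ \le\ (\alpha'-\alpha)^{-1}\,\|\phi\|_{\alpha'} .
\]
Let $u$ be any product of $l$ letters, of which $a$ are $\bar V$ and $b$ are $R$.
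Starting from $\alpha=1$ and lowering $\alpha$ by $1/a$ at each $\bar V$, we
obtain
\[
\|u\psi\|\ \le\ 6\cdot12^l\,a^a\,\theta^{-a}\gamma^{-b},
\]
with $0^0=1$. A word has the form $w=uPu'=|u\psi\ra\la u'^*\psi|$. If $l,a,b$ now
count the letters of $w$, then both $\|w\|$ and $|\Tr w|$ are at most
$36\cdot12^l\,a^a\theta^{-a}\gamma^{-b}$.

A monomial of length at most $6j$ contains at most $6j$ words. If it has $j$
letters $\bar V$ and $b$ letters $R$, its norm is therefore at most
$432^{6j}\,j^j\,\theta^{-j}\gamma^{-b}$. We multiply by $72^jj!\le(72j)^j$ and
use $\theta^{-1}\gamma^{-2}=28k\lambda$ to get \eqref{bounds}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tree}}\label{sec:tree}

For $z\in\mathbb C\cup\{\infty\}$ we define a qubit state and a projection by
\[
|z\ra\ =\ \frac{|0\ra+z|1\ra}{\sqrt{1+|z|^2}},\qquad q(z)\ =\ 1-|z\ra\la z| ,
\]
where $|\infty\ra$ is the second basis vector. Fix an integer $r\ge2$ and let
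$b=32r^2+1$. Consider one parent qubit and $b$ children, with basis vectors
$|x_0,x_1,\dots,x_b\ra$. Let $h$ be the orthogonal projection whose kernel
consists of the vectors whose amplitudes depend only on
\[
r\,x_0+x_1+\dots+x_b .
\]
This kernel contains $|z^r\ra\otimes|z\ra^{\otimes b}$ for every $z$. Lemma
\ref{lem:gear} provides a constant $C_r\ge1$ such that, for all $z$,
\begin{equation}\label{gear}
q_0(z^r)\ \le\ C_r\,h+\frac12\sum_{i=1}^bq_i(z).
\end{equation}

Take the complete $b$-ary tree of height $\ell\ge1$. For each internal vertex
$v$, let $h_v$ be a copy of $h$ that acts on $v$ and its children. Given $z$, put
$z_v=z^{r^j}$ for each vertex $v$ at height $j$ above the leaves, and write $q_v$
for $q(z_v)$ acting on $v$. We sum \eqref{gear} over the internal vertices and
add $\sum_{\rm leaves}q_v$ to both sides. Each vertex has at most one parent, so
\begin{equation}\label{treegap}
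\sum_{{\rm all}\ v}q_v\ \le\ 2\,C_r\,
\Big(\sum_{{\rm internal}\ v}h_v+\sum_{{\rm leaves}\ v}q_v\Big).
\end{equation}
Both sides annihilate $\bigotimes_v|z_v\ra$, and the left side is at least $1$ on
the orthogonal complement of this vector.

Now define
\[
H(s)\ =\ \frac12\sum_{{\rm internal}\ v}h_v\ -\ \frac14\sum_{{\rm leaves}\ v}(X_v+sY_v).
\]
Assumption \ref{a1} holds with $k=b+1$. With $z=e^{i\arctan s}$, we have
\[
-\tfrac12(X+sY)\ =\ \sqrt{1+s^2}\,\big(q(z)-\tfrac12\big).
\]
By \eqref{treegap}, the ground state of $H(s)$ is $\bigotimes_v|z_v\ra$, and
Assumption \ref{a2} holds with $\gamma=1/(4C_r)$. In particular,
\[
\Tr\big(P(s)X_o\big)\ =\ \cos\big(r^\ell\arctan s\big).
\]
This function takes the values $1$ and $-1$ alternately at $M+1$ points of
$[0,1]$, where $M=\lfloor r^\ell/4\rfloor$. Every schedule reaches these points
for the first time in increasing order.

The root occurs in only one term, so $\|[H(s),X_o]\|\le1$. The expectation
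$\la\psi(t),X_o\psi(t)\ra$ therefore changes at a rate of at most $1$. If it
always differs from the ground state value by less than $1/2$, it must change by
more than $1$ on each of $M$ consecutive time intervals. Hence $T>M$.

Finally, $n\le2b^\ell$, so $r^\ell\ge(n/2)^{\log r/\log b}$. The exponent tends
to $1/2$ as $r\to\infty$. We choose $r$ so that it exceeds $1/2-\delta$, and then
take $\ell$ large.\qed

\subsection{Proof of Theorem \ref{thm:toric}}\label{sec:toric}

We build the toric code one column at a time. Each vertex of the lattice carries
a tree, whose root switches rapidly when the turn of its column comes.

Let $p=(x,y)$ range over $\{1,\dots,L\}^2$. We place a qubit on the horizontal
edge $e(p)$ from $p$ to $(x+1,y)$, for every $p$, and on each vertical edge
between two such vertices. Let $A_p$ be the product of the operators $X$ on the
edges at $p$. For each unit square $f$ with lower left corner $(x,y)$, $y<L$, let
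$B_f$ be the product of the operators $Z$ on those sides of $f$ that carry a
qubit. Each $B_f$ commutes with all $A_p$ and all $Z_e$.

The basis vectors on which all $B_f=1$ correspond bijectively to functions
$g:\{1,\dots,L\}^2\to\mathbb Z_2$. The value on an edge is the sum of the values
of $g$ at its ends, where $g=0$ in column $L+1$. To see this, define $g(p)$ as
the sum along the horizontal edges to the right of $p$. In the variables $g$,
\begin{equation}\label{dual}
A_p=X_p,\qquad Z_{e(p)}=Z_pZ_{p+(1,0)},
\end{equation}
where the last factor is absent for $x=L$. The \emph{toric code state} is the
unique state with all $A_p=B_f=1$.

To each $p$ we attach a tree as in Section \ref{sec:tree}, with $r=2$, $b=129$,
root $o_p$, and the smallest height $\ell$ for which $2^\ell\ge4L(L+1)$. The
total number of qubits is $O(L^2\,129^\ell)$, which is at most $L^{17}$ for large
$L$. On each leaf of this tree we put the field
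\[
\tfrac12(-X+u_pZ)\ =\ \sqrt{1+u_p^2}\,\big(q(z_p)-\tfrac12\big),\qquad
u_p=s-\frac x{L+1},\quad z_p=e^{\operatorname{arsinh}u_p}.
\]
The state of the root that corresponds to $z_p$ is $|w_p\ra$, where
$w_p=z_p^{2^\ell}$. Since $|\operatorname{arsinh}u|\ge|u|/2$ for $|u|\le1$,
\begin{equation}\label{switch}
w_p\ge e^{L}\ \ \text{if}\ \ u_p\ge\frac1{2(L+1)},\qquad
w_p\le e^{-L}\ \ \text{if}\ \ u_p\le-\frac1{2(L+1)} .
\end{equation}

We couple the root to the edges at $p$ by
\[
M_p=a_p^*a_p,\qquad
a_p\ =\ \la0|_{o_p}\otimes\pi_p\ +\ \la1|_{o_p}\otimes\pi_p(1-A_p),\qquad
\pi_p=\tfrac12(1-Z_{e(p)}).
\]
Here $\la0|$ and $\la1|$ are the basis covectors of the root qubit. Since $A_p$
and $Z_{e(p)}$ anticommute, $\|a_p\|^2=3$. For $w\ge0$, the operator $a_p$ maps
$|w\ra\otimes\phi$ to $(1+w^2)^{-1/2}\,\pi_p(1+w-wA_p)\phi$. Multiplying out
gives
\begin{equation}\label{compress}
\la w|M_p|w\ra\ =\ \kappa(w)\,Q_p(w),\qquad
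\kappa(w)=\frac{(1+w)^2+w^2}{1+w^2}\in[1,3],
\end{equation}
where $Q_p(w)$ is the projection
\[
Q_p(w)\ =\ \tfrac12\big(1-Z_{e(p)}\cos\vartheta-A_p\sin\vartheta\big),\qquad
\tan\frac\vartheta2=\frac w{1+w}.
\]
Thus $Q_p(0)=\frac12(1-Z_{e(p)})$ and $Q_p(\infty)=\frac12(1-A_p)$. Also
\begin{equation}\label{round}
\|Q_p(w)-Q_p(0)\|\le w,\qquad\|Q_p(w)-Q_p(\infty)\|\le1/w .
\end{equation}
Write $q=q_{o_p}$ for the projection $q(w_p)$ on the root. By \eqref{compress},
every vector $\phi$ satisfies
\begin{equation}\label{control}
\la\phi,Q_p(w_p)\phi\ra\ \le\ \|a_p(1-q)\phi\|^2+\|q\phi\|^2
\ \le\ 2\,\la\phi,M_p\phi\ra+7\,\|q\phi\|^2 .
\end{equation}

Let $8H(s)$ be the sum of all the $h_v$, all the leaf fields, all the $M_p$ and
all the $\frac12(1-B_f)$. This is a linear path, it satisfies Assumption
\ref{a1} with $k=130$, and its interaction graph has bounded degrees. Let $K(s)$
be obtained from $8H(s)$ by dropping the scalar $-\frac12\sqrt{1+u_p^2}$ from
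each leaf field. By \eqref{treegap} and \eqref{control},
\begin{equation}\label{KN}
K(s)\ \ge\ c_0\,N,\qquad
N\ =\ \sum_vq_v+\sum_pQ_p(w_p)+\sum_f\tfrac12(1-B_f),
\end{equation}
where $v$ runs over the vertices of all the trees and $c_0=1/(16C_2)$.

Choose a column $x_*$ for which $|s-x_*/(L+1)|$ is smallest. Let $\tilde N$ be
obtained from $N$ by replacing $Q_p(w_p)$ with $Q_p(\infty)$ for $x<x_*$ and with
$Q_p(0)$ for $x>x_*$. By \eqref{switch} and \eqref{round},
\[
\|N-\tilde N\|\ \le\ \delta_L\ :=\ L^2e^{-L}.
\]
The operator $A_p$ fails to commute with $Z_{e(p')}$ only if $p'=p$ or $p'$ is
the left neighbor of $p$. Hence $\tilde N$ is a sum of commuting projections. Its
kernel is one dimensional. Indeed, the tree qubits are fixed by the $q_v$, and in
the variables \eqref{dual} the remaining conditions read
\[
X_p=1\ \ (x<x_*),\qquad
Z_p\cos\vartheta+X_p\sin\vartheta=1\ \ (x=x_*),\qquad
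Z_p=1\ \ (x>x_*).
\]
Let $\Phi$ be a unit vector in this kernel. From \eqref{KN}, \eqref{compress} and
\eqref{round} we get
\[
K(s)\ \ge\ c_0\big(1-|\Phi\ra\la\Phi|\big)-c_0\,\delta_L,\qquad
\la\Phi,K(s)\Phi\ra\ \le\ 3\,\delta_L .
\]
By the min-max principle, the lowest eigenvalue of $K(s)$ is at most $3\delta_L$
and the second is at least $c_0(1-\delta_L)$. So Assumption \ref{a2} holds with
$\gamma=c_0/16$ for large $L$. The same two inequalities show that the ground
state is within $O(\sqrt{\delta_L})$ of $\Phi$, up to a phase.

For $s=0$ and $s=1$, \eqref{switch} applies to every column, so we may replace
$Q_p(w_p)$ in column $x_*$ as well. Then $\Phi$ is a product state for $s=0$. For
$s=1$ it is the toric code state tensored with a product state. This proves
part 1.

Let $U$ satisfy \eqref{local}. By part 1 and Lemma \ref{lem:strings}, $U\psi_0$
is at distance at least $0.23-2e^{-L/3}\ge1/5$ from every unit vector in
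$\Ran P(1)$. Its distance from $\Ran P(1)$ is then at least
$\frac15\sqrt{1-1/100}>\frac16$, which is part 2.\qed

\section{Appendix}

We prove here the three lemmas that were used above. The first is the only place
where the locality of the Hamiltonian enters the proof of Theorem
\ref{thm:main}.

\begin{lem}[A Combes--Thomas estimate]\label{lem:CT}
Let $H$ and $V$ be as in Lemma \ref{lem:bound}, and let
$\theta=\sqrt{\gamma/n}/(28k)$. For real $z$ with $|z|\le\theta$,
\[
\|e^{zV}Pe^{-zV}\|\le6,\qquad
\|e^{zV}Re^{-zV}\|\le12/\gamma,\qquad
\|e^{z\bar V}\psi\|\le6 .
\]
\end{lem}

\begin{proof}
Expand the $j$-fold commutator $\operatorname{ad}_V^jH$ into local terms. After
$l-1$ commutators, a term is supported on at most $kl$ sites. The next commutator
therefore multiplies the sum of the norms by at most $2kl$, and
$\|\operatorname{ad}_V^jH\|\le n\,(2k)^j\,j!$. Let $K=H-E\ge0$. For complex $z$
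with $|z|\le1/(4k)$, it follows that
\begin{equation}\label{taylor}
e^{zV}Ke^{-zV}\ =\ K+z\,[V,K]+\mathcal E(z),\qquad
\|\mathcal E(z)\|\le8k^2n\,|z|^2 .
\end{equation}
Put $\tau=7\theta\le1/(4k)$, so that $8k^2n\tau^2=\gamma/2$. For $z=\pm i\tau$,
the left side of \eqref{taylor} is nonnegative. Hence
\[
\pm\,i\tau\,[V,K]\ \le\ K+\gamma/2 .
\]
With $G=(K+\gamma/2)^{-1/2}$, this says that $\|G[V,K]G\|\le1/\tau$. Since
$\|G\|^2=2/\gamma$, we conclude that for $|z|\le\theta$,
\[
\big\|G\,(e^{zV}Ke^{-zV}-K)\,G\big\|\ \le\ \frac{|z|}\tau+\frac{|z|^2}{\tau^2}
\ \le\ \frac8{49}\ <\ \frac16 .
\]
For $|w|=\gamma/2$, the gap condition shows that $G(K-w)G$ has an inverse of norm
at most $3$. By the Neumann series, $G(e^{zV}Ke^{-zV}-w)G$ has an inverse of norm
at most $6$. Therefore
\[
\|e^{zV}(K-w)^{-1}e^{-zV}\|\ \le\ 12/\gamma .
\]
The first two claims now follow from
\[
P=-\frac1{2\pi i}\oint_{|w|=\gamma/2}(K-w)^{-1}\,dw,\qquad
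R=\frac1{2\pi i}\oint_{|w|=\gamma/2}(K-w)^{-1}\,\frac{dw}w .
\]
For real $z$, the first claim reads
$\|e^{z\bar V}\psi\|\,\|e^{-z\bar V}\psi\|\le6$. Each factor is at least $1$, by
Jensen's inequality and $\la\psi,\bar V\psi\ra=0$. This gives the third claim.
\end{proof}

\begin{lem}[The estimate at one vertex]\label{lem:gear}
For $r\ge2$ and $b=32r^2+1$, there is $C_r\ge1$ such that \eqref{gear} holds for
all $z\in\mathbb C\cup\{\infty\}$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{onker}
\la\phi,q_0(z^r)\phi\ra\ \le\ \frac14\sum_{i=1}^b\la\phi,q_i(z)\phi\ra
\qquad\text{for }\phi\in\ker h .
\end{equation}
By continuity we may assume $z\ne\infty$. Let the amplitudes of $\phi$ be
$F(rx_0+x_1+\dots+x_b)$. Put $t=|z|^2$ and, for $0\le j<b+r$,
\[
d_j=|F(j+1)-zF(j)|^2,\qquad
\beta_j=\binom{b-1}j+\binom{b-1}{j-r},
\]
where binomial coefficients vanish outside their usual range. Then
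\[
\sum_{i=1}^b\la\phi,q_i(z)\phi\ra=\frac b{1+t}\sum_j\beta_jd_j,\qquad
\la\phi,q_0(z^r)\phi\ra=\sum_{l=0}^b\binom bl\frac{|F(l+r)-z^rF(l)|^2}{1+t^r}.
\]
By telescoping and the Cauchy--Schwarz inequality,
\[
|F(l+r)-z^rF(l)|^2\ \le\ r\sum_{j=l}^{l+r-1}t^{\,l+r-1-j}\,d_j .
\]
For $0\le a\le r-1$ we have $t^a(1+t)\le2(1+t^r)$. Hence
\begin{equation}\label{sumbin}
\la\phi,q_0(z^r)\phi\ra\ \le\ \frac{2r}{1+t}\sum_jd_j\sum_{l=j-r+1}^{j}\binom bl .
\end{equation}

Write $b-1=2\mu$, so that $\mu=16r^2$. We claim that
$\binom{2\mu}a\le2\beta_j$ for $j-r\le a\le j$. If $\mu\notin[j-r,j]$, this
follows from monotonicity. Otherwise $u=j-\mu$ lies in $[0,r]$, and the claim
follows from
\[
\binom{2\mu}j\Big/\binom{2\mu}\mu\ =\ \prod_{i=1}^u\Big(1-\frac{2i-1}{\mu+i}\Big)
\ \ge\ 1-\frac{r^2}\mu\ \ge\ \frac12 .
\]
By Pascal's rule, each $\binom bl$ in \eqref{sumbin} is at most $4\beta_j$. So
\eqref{sumbin} is at most $8r^2(1+t)^{-1}\sum_j\beta_jd_j$. Since $8r^2/b<1/4$,
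this proves \eqref{onker}.

All the operators in \eqref{gear} annihilate
$\Omega(z)=|z^r\ra\otimes|z\ra^{\otimes b}$. If no constant works, then for every
integer $N$ there are $z_N$ and a unit vector $\phi_N\perp\Omega(z_N)$ such that
\[
N\la\phi_N,h\phi_N\ra+\frac12\sum_i\la\phi_N,q_i(z_N)\phi_N\ra
\ <\ \la\phi_N,q_0(z_N^r)\phi_N\ra .
\]
By compactness, a subsequence of $(z_N,\phi_N)$ converges to some $(z,\phi)$.
Here $\phi$ is a unit vector in $\ker h$, it is orthogonal to $\Omega(z)$, and
$\frac12\sum_i\la\phi,q_i(z)\phi\ra\le\la\phi,q_0(z^r)\phi\ra$. Together with
\eqref{onker}, this forces all these expectations to vanish. Then $\phi$ is a
multiple of $\Omega(z)$, a contradiction.
\end{proof}

\begin{lem}[Crossing strings]\label{lem:strings}
In the setting of Section \ref{sec:toric}, let $\Omega$ be a product unit vector,
and let $\Phi$ be a unit vector on which all $A_p=B_f=1$. If $L$ is large and $U$
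satisfies \eqref{local}, then $\Delta:=\|U\Omega-\Phi\|\ge0.23$.
\end{lem}

\begin{proof}
Let $a=\lfloor L/10\rfloor$. The product of the $B_f$ inside $[a,5a]^2$ is a loop
of operators $Z$. We write it as $W_1W_2$, where $W_1$ is the part on the right
side of the square. The product of the $A_p$ with $p\in[3a,7a]^2$ is a loop of
operators $X$, on the edges that cross the boundary of
$[3a-\frac12,7a+\frac12]^2$. We write it as $W_1'W_2'$, where $W_1'$ is the part
on the bottom side. Each of these four unitaries acts on at most $2L$ sites, and
\[
W_1\Phi=W_2\Phi,\qquad W_1'\Phi=W_2'\Phi,\qquad W_1W_1'=-W_1'W_1 .
\]
The last identity holds because $W_1$ and $W_1'$ share exactly one edge.

Let $S_i$ and $S_i'$ be the sets of sites within graph distance $L/25$ of the
supports of $W_i$ and $W_i'$. Put $I=S_1\cap S_2$ and $I'=S_1'\cap S_2'$. We
assign to each edge qubit the midpoint of its edge, and to each tree qubit the
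vertex $p$ of its tree. Adjacent sites then have positions at distance at most
$1$ in the maximum norm. So the sites of $I$ lie within $L/25$ of the two ends of
the right side of the first square. Those of $I'$ lie within $L/25$ of the two
ends of the bottom side of the second. The ends of either segment are at distance
at least $2a-\frac12$ from the other segment. Hence, for large $L$,
\begin{equation}\label{disj}
I\cap S_1'=\emptyset,\qquad I'\cap S_1=\emptyset .
\end{equation}

Let $\tilde W_i$ be the Haar average of $U^*W_iU$ under conjugation by the
unitaries that act outside $S_i$. It is a contraction supported in $S_i$, and
$\|\tilde W_i-U^*W_iU\|\le1/100$ by \eqref{local}. We define $\tilde W_i'$ in the
same way. Since $W_1\Phi=W_2\Phi$,
\[
\|\tilde W_1\Omega-\tilde W_2\Omega\|\ \le\ \nu\ :=\ 2\Delta+\tfrac2{100}.
\]
Let $\mathcal P$ project each site outside $S_2$ onto its state in $\Omega$. It
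fixes $\tilde W_2\Omega$, so $\mathcal P\tilde W_1\Omega$ is within $\nu$ of
$\tilde W_1\Omega$. This vector has norm at most $1$ and agrees with $\Omega$ on
all sites outside $I$. It therefore equals $\Gamma\Omega$ for some contraction
$\Gamma$ supported in $I$. Likewise, $\|\tilde W_1'\Omega-\Gamma'\Omega\|\le\nu$
for some contraction $\Gamma'$ supported in $I'$.

By \eqref{disj}, $\Gamma'$ commutes with $\tilde W_1$ and with $\Gamma$, and
$\Gamma$ commutes with $\tilde W_1'$. Thus $\tilde W_1\tilde W_1'\Omega$ and
$\tilde W_1'\tilde W_1\Omega$ are both within $2\nu$ of $\Gamma\Gamma'\Omega$. On
the other hand, $W_1$ and $W_1'$ anticommute, so
$\|[\tilde W_1,\tilde W_1']\Omega\|\ge2-4/100$. We conclude that
$4\nu\ge2-4/100$, that is, $\Delta\ge0.235$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AT} D. Aharonov and Y. Touati, Quantum circuit depth lower bounds for
homological codes, arXiv:1810.03912.
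\bibitem{BDF} S. Bachmann, W. De Roeck and M. Fraas, The adiabatic theorem and
linear response theory for extended quantum systems, Commun. Math. Phys. {\bf 361}
(2018), 997--1027.
\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims,
Automorphic equivalence within gapped phases of quantum lattice systems, Commun.
Math. Phys. {\bf 309} (2012), 835--871.
\bibitem{BKMP} N. Berger, C. Kenyon, E. Mossel and Y. Peres, Glauber dynamics on
trees and hyperbolic graphs, Probab. Theory Related Fields {\bf 131} (2005),
311--340.
\bibitem{BHV} S. Bravyi, M. B. Hastings and F. Verstraete, Lieb--Robinson bounds
and the generation of correlations and topological quantum order, Phys. Rev.
Lett. {\bf 97} (2006), 050401.
\bibitem{CT} J. M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions
for multiparticle Schr\"odinger operators, Commun. Math. Phys. {\bf 34} (1973),
251--270.
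\bibitem{Cu} J. Cunningham, An $O(g^{-2}\log(g^{-1}))$ bound on the time
complexity of adiabatic ground-state tracking, arXiv:2612.04827.
\bibitem{DKLOR} W. De Roeck, V. Khemani, Y. Li, N. O'Dea and T. Rakovszky, LDPC
stabilizer codes as gapped quantum phases: stability under graph-local
perturbations, arXiv:2411.02384.
\bibitem{EH} A. Elgart and G. A. Hagedorn, A note on the switching adiabatic
theorem, J. Math. Phys. {\bf 53} (2012), 102202.
\bibitem{Ha} J. Haah, An invariant of topologically ordered states under local
unitary transformations, Commun. Math. Phys. {\bf 342} (2016), 771--801.
\bibitem{HL} A. Hamma and D. A. Lidar, Adiabatic preparation of topological
order, Phys. Rev. Lett. {\bf 100} (2008), 030502.
\bibitem{HK} M. B. Hastings and T. Koma, Spectral gap and exponential decay of
correlations, Commun. Math. Phys. {\bf 265} (2006), 781--804.
\bibitem{HW} M. B. Hastings and X.-G. Wen, Quasiadiabatic continuation of quantum
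states, Phys. Rev. B {\bf 72} (2005), 045141.
\bibitem{JRS} S. Jansen, M.-B. Ruskai and R. Seiler, Bounds for the adiabatic
approximation with applications to quantum computation, J. Math. Phys. {\bf 48}
(2007), 102111.
\bibitem{Ki} A. Kitaev, Fault-tolerant quantum computation by anyons, Ann. Phys.
{\bf 303} (2003), 2--30.
\bibitem{KAAV} T. Kuwahara, I. Arad, L. Amico and V. Vedral, Local reversibility
and entanglement structure of many-body ground states, arXiv:1502.05330.
\bibitem{LPS} C. R. Laumann, S. A. Parameswaran and S. L. Sondhi, There are no
Goldstone bosons on the Bethe lattice, arXiv:0906.5098.
\bibitem{LGAB} A. Lavasani, M. J. Gullans, V. V. Albert and M. Barkeshli, On
stability of $k$-local quantum phases of matter, arXiv:2405.19412.
\bibitem{LGC} O. Lychkovskiy, O. Gamayun and V. Cheianov, Time scale for
adiabaticity breakdown in driven many-body systems and orthogonality catastrophe,
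Phys. Rev. Lett. {\bf 119} (2017), 200401.
\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young, Quasi-locality bounds for
quantum lattice systems I, J. Math. Phys. {\bf 60} (2019), 061101.
\bibitem{Ne} G. Nenciu, Linear adiabatic theory. Exponential estimates, Commun.
Math. Phys. {\bf 152} (1993), 479--496.
\bibitem{WNO} X. Wang, Z. Nussinov and G. Ortiz, Boundary-sensitive quantum order
on non-amenable lattices, arXiv:2610.26859.
\end{thebibliography}

\end{document}
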